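\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\Prob}{\mathbb P}
\newcommand{\eps}{\varepsilon}

\title{The sharp uniform lower bound on the dimension of Bernoulli convolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the smallest value taken by the Hausdorff dimension of the Bernoulli
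convolution $\mu_\lambda$ for $\frac12<\lambda<1$. If $\tau$ is the reciprocal
of the tribonacci number, then
$$
\dim_H\mu_\lambda\ \ge\ \dim_H\mu_\tau=0.9804093195\ldots,
$$
with equality only for $\lambda=\tau$. This proves a conjecture of Feng and
Feng. The new ingredient is an entropy inequality which makes the dimension jump
upwards when an exact overlap is perturbed. We also show that
$1-\dim_H\mu_\lambda$ is superexponentially small in $(1-\lambda)^{-1}$ as
$\lambda\to1$, and that it stays away from zero along a sequence of Pisot
parameters converging to~$\tau$.
\end{abstract}

\tableofcontents

\section{Introduction}

This note is about the way the dimension of a self-similar measure depends on
the contraction ratio. We first describe the classical family to which our main
result applies.

\subsection{Bernoulli convolutions}

For $0<\lambda<1$ the Bernoulli convolution $\mu_\lambda$ is the law of
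\begin{equation}\label{eq:X}
X=\sum_{k=1}^\infty \xi_k\lambda^k,
\end{equation}
where the digits $\xi_k$ are independent and uniformly distributed on $\{0,1\}$.
(Digits $\pm1$ give an affine image of the same measure.) Throughout we write
$\beta=\lambda^{-1}$.

\begin{definition}
The \emph{Hausdorff dimension} $\dim_H\mu$ of a probability measure $\mu$ is the
infimum of the Hausdorff dimensions of the Borel sets of full measure.
\end{definition}

\begin{definition}
A \emph{Pisot number} is a real algebraic integer greater than $1$ whose other
conjugates have modulus less than $1$. Examples are the golden mean
$\beta_2=\frac{1+\sqrt5}2$ and the \emph{tribonacci number}
$\beta_3=1.8392867\ldots$, the real root of $x^3-x^2-x-1$. We put
$\tau=\beta_3^{-1}$.
\end{definition}

Erd\H os~\cite{E39} discovered that $\mu_\lambda$ is singular when
$\beta\in(1,2)$ is a Pisot number, and Garsia~\cite{G63} showed that its
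dimension is then less than one. Such \emph{dimension drops} are rare.
Solomyak~\cite{So95} proved absolute continuity for almost every
$\lambda\in(\frac12,1)$, Hochman~\cite{H14} gave an entropy formula for the
dimension at algebraic parameters, and Varj\'u~\cite{V19} ruled out a drop at
transcendental ones. A recent preprint of Cheng, Fang, Ma and Zhang~\cite{CFMZ}
exhibits drops at the quartic Salem numbers as well.

The dimension for the golden mean was computed by Alexander and
Zagier~\cite{AZ91}. For the tribonacci number, Grabner, Kirschenhofer and
Tichy~\cite{GKT02} and, independently, Feng~\cite{F05} found
\begin{equation}\label{eq:value}
\dim_H\mu_\tau=0.98040931953\pm10^{-11}.
\end{equation}
Our main result says that this is the deepest of all the drops.

\begin{theorem}\label{t:main}
\begin{enumerate}
\item For every $\frac12<\lambda<1$,
$$
\dim_H\mu_\lambda\ge\dim_H\mu_\tau=0.9804093195\ldots
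$$
\item The minimum is attained only at $\tau$, and it is an isolated value: there
is $\gamma>0$ such that $\dim_H\mu_\lambda\ge\dim_H\mu_\tau+\gamma$ for all
$\lambda\in(\frac12,1)\setminus\{\tau\}$.
\item If $0<|\lambda^{-1}-\beta_3|\le10^{-5}$, then $\dim_H\mu_\lambda>0.9811$.
\end{enumerate}
\end{theorem}

Earlier uniform lower bounds are $0.82$, due to Hare and Sidorov~\cite{HS18},
and $0.96399$, obtained by Kleptsyn, Pollicott and
Vytnova~\cite[Theorem~1.4]{KPV} by way of the correlation dimension. The
strongest previous result that we know of is the following.

\begin{theorem}[Feng and Feng {\cite[Theorem 1.2]{FF22}}]\label{t:FF}
One has $\dim_H\mu_\lambda\ge0.98040856$ for all $\frac12<\lambda<1$. If
$\sqrt2<\beta<2$ and $|\beta-\beta_3|\ge10^{-8}$, then
$\dim_H\mu_\lambda>\dim_H\mu_\tau$.
\end{theorem}

Feng and Feng conjectured that $\tau$ is the unique
minimiser~\cite[Conjecture~1.3]{FF22}, and Theorem~\ref{t:main} confirms this.
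The obstacle is that a bound valid on a whole interval around $\tau$ can never
exceed $\dim_H\mu_\tau$, however short the interval is. One needs an argument
which distinguishes $\tau$ from parameters arbitrarily close to it.

\begin{remark}
Part (iii) supplies this argument, and its proof can be checked by hand. Parts
(i) and (ii) follow from it together with~\eqref{eq:value} and
Theorem~\ref{t:FF}, whose published proof is computer assisted. The constant
$\gamma$ comes from a compactness argument and is not explicit.
\end{remark}

In view of (iii) one may ask whether $\dim_H\mu_\lambda\to1$ as
$\lambda\to\tau$ with $\lambda\ne\tau$. The answer is negative.

\begin{theorem}\label{t:pisot}
Let $\theta$ be $\beta_2$ or $\beta_3$. There exist $c>0$ and Pisot numbers
$\theta_n>\theta$ converging to $\theta$ such that
$\dim_H\mu_{1/\theta_n}\le1-c$ for all large $n$.
\end{theorem}

The correlation dimension is at most the Hausdorff dimension, so this proves the
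conjecture made on numerical grounds in~\cite[\S3.3.3]{KPV}. The degrees of the
$\theta_n$ necessarily tend to infinity. Thus the dimension need not approach
$1$ along Pisot numbers of large degree, contrary to the expectation
in~\cite[\S2]{BK21}.

Near $\lambda=1$ much better lower bounds hold. Breuillard and
Varj\'u~\cite{BV19} deduced from Lehmer's conjecture that the dimension equals
$1$ there, and the unconditional bound $1-c(1-\lambda)$ was proved
in~\cite[Theorem~1.8]{KPV}. Our method improves the latter as follows.

\begin{theorem}\label{t:near1}
For all $\lambda<1$ sufficiently close to $1$,
$$
\dim_H\mu_\lambda\ge1-(1-\lambda)^{\frac1{9(1-\lambda)}}.
$$
\end{theorem}

\subsection{Iterated function schemes with exact overlaps}

The jump at $\tau$ is an instance of a general phenomenon. Fix distinct real
numbers $c_1,\dots,c_\ell$ and a probability vector $(p_1,\dots,p_\ell)$ with
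positive entries. The stationary measure of the \emph{scheme of similarities}
$x\mapsto\lambda(x+c_j)$ with these weights is the law of the
series~\eqref{eq:X}, where now $\Prob(\xi_k=c_j)=p_j$. We denote it by
$\mu_\lambda$ too.

\begin{definition}
The scheme has an \emph{exact overlap} at $\lambda_0$ if there are distinct
words $u,v\in\{c_1,\dots,c_\ell\}^n$, for some $n$, with
$\sum_{k=1}^n(u_k-v_k)\lambda_0^k=0$.
\end{definition}

\begin{example}
For Bernoulli convolutions the words $1000$ and $0111$ overlap exactly at
$\tau$. For the digits $\{0,1,3\}$ the words $10$ and $03$ do so at $\frac13$.
\end{example}

\begin{theorem}\label{t:jump}
Suppose that a scheme of similarities has an exact overlap at
$\lambda_0\in(0,1)$ and that $\dim_H\mu_{\lambda_0}<1$. Then
$$
\liminf_{\lambda\to\lambda_0,\ \lambda\ne\lambda_0}\dim_H\mu_\lambda>\dim_H\mu_{\lambda_0}.
$$
For Bernoulli convolutions this holds at every $\lambda_0\in(\frac12,1)$ with
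$\dim_H\mu_{\lambda_0}<1$. In particular, every dimension drop is a strict local
minimum.
\end{theorem}

\begin{remark}
The non-strict inequality is the known lower semicontinuity of the dimension,
see~\cite[Theorem~1.8]{HoS12}. For a general scheme, the recent proofs of the
exact overlaps conjecture~\cite{KK26,OA26} show that the hypotheses hold
whenever $\dim_H\mu_{\lambda_0}$ is less than both $1$ and
$\sum p_j\log p_j/\log\lambda_0$. We do not use those two papers.
\end{remark}

\subsection{Approach to the lower bounds}

When an exact overlap is perturbed, two coinciding copies of $\mu_\lambda$ move
a tiny distance apart. We measure the effect by the following quantity, in which
$I$ denotes mutual information.

\begin{definition}
Let $\eta$ be uniform on $\{0,1\}$ and independent of $X$. The
\emph{translation information} of $\mu_\lambda$ is the function
$$
\Phi_\lambda(t)=I(\eta\,;X+t\eta),\qquad t\in\bbR.
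$$
\end{definition}

This is the Jensen--Shannon divergence between $\mu_\lambda$ and its translate
by $t$, and it vanishes at $t=0$. The key result is that a dimension drop keeps
it away from zero for all other~$t$.

\begin{theorem}\label{t:key}
Let $t\ne0$.
\begin{enumerate}
\item For Bernoulli convolutions with $\frac12<\lambda<1$,
$$
\Phi_\lambda(t)\ge\lambda\,(1-\dim_H\mu_\lambda)\log\beta .
$$
\item For any scheme of similarities and any integer $M\ge\beta$,
$$
\Phi_\lambda(t)\ge\frac12\left(\frac{(1-\dim_H\mu_\lambda)\log\beta}{M\log(M+1)}\right)^2 .
$$
\end{enumerate}
\end{theorem}

The proofs of Theorems~\ref{t:main}(iii) and~\ref{t:jump} then have two steps.
\begin{enumerate}
\item[]Step 1: Write the dimension as a positive multiple of $\Phi_\lambda(t)$,
where $t$ is the defect of the overlap, plus a term whose lower bound survives
perturbation.
\item[]Step 2: Apply Theorem~\ref{t:key} and solve the resulting inequality for
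the dimension.
\end{enumerate}

Several ideas are borrowed. As in~\cite{FF22}, we start from the dimension
formula of Feng and Hu~\cite{FH09}. The principle that a measure of dimension
less than one gains entropy under convolution is due to Hochman~\cite{H14}.
Comparing the entropies of a measure smoothed at two scales is a technique of
Breuillard and Varj\'u~\cite{BV19,BV20}. The renormalisation in
\S\ref{ss:renorm} is a perturbed version of the recursive structure used for the
exact computations in~\cite{AZ91,F05,GKT02}.

\section{Dimension and information}

Here we gather the facts about entropy needed later. Logarithms are natural, $h$
denotes differential entropy, and we abbreviate $d(\lambda)=\dim_H\mu_\lambda$.
We use freely the chain rule, the data processing inequality, Pinsker's
inequality, the concavity of mutual information in the input distribution, and
its lower semicontinuity under weak convergence of joint laws;
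see~\cite{CT06,PW25}.

\subsection{Formulae for the dimension}

The theorem of Feng and Hu~\cite[Theorem~2.8]{FH09}, in the form given
in~\cite[\S2]{FF22}, states that for any scheme of similarities
\begin{equation}\label{eq:FH}
d(\lambda)\log\beta=I(\xi_1;X).
\end{equation}
The law of $(\xi_1,X)$ is weakly continuous in $\lambda$, so $d$ is lower
semicontinuous.

For Bernoulli convolutions we need three further facts. First,
\begin{equation}\label{eq:power}
d(\lambda)\ge d(\lambda^k)\qquad\text{for all integers }k\ge1,
\end{equation}
see~\cite[Lemma~5.1]{FF22}. Second, $d(\lambda)=1$ for transcendental
$\lambda\in(\frac12,1)$, by~\cite{V19}. Third, for algebraic $\lambda$ Hochman's
theorem~\cite{H14} (see also~\cite{BV20}) gives
\begin{equation}\label{eq:hochman}
d(\lambda)=\min\Bigl\{1,\frac{g(\lambda)}{\log\beta}\Bigr\},\qquad
g(\lambda):=\lim_{n\to\infty}\frac1nH\Bigl(\sum_{k=1}^n\xi_k\lambda^k\Bigr),
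\end{equation}
where $H$ is Shannon entropy.

\subsection{Smoothing at two scales}

The next two statements hold for any scheme of similarities.

\begin{lemma}\label{l:scales}
Let $Z$ be independent of the digits, and either Gaussian or uniform on an
interval. Then
$$
h(X+\beta Z)-h(X+Z)=\log\beta-I(\xi_1;X+Z).
$$
\end{lemma}

\begin{proof}
The entropies are finite, because the variables have bounded densities and
finite variance. We have $X+Z=\lambda\xi_1+\lambda(X'+\beta Z)$, where $X'$ is a
copy of $X$ independent of $(\xi_1,Z)$. Hence
$h(X+Z\mid\xi_1)=h(X+\beta Z)-\log\beta$. Subtracting this from $h(X+Z)$ gives
$I(\xi_1;X+Z)$.
\end{proof}

\begin{corollary}\label{c:scales}
Let $U$ and $S$ be uniform on $[0,1)$ and $[0,\beta)$ respectively, independent
of each other and of the digits. Then for every $r>0$
$$
(1-d(\lambda))\log\beta\le I\bigl(S;X+rU+rS\bigr).
$$
\end{corollary}

\begin{proof}
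By data processing and~\eqref{eq:FH}, $I(\xi_1;X+rU)\le d(\lambda)\log\beta$.
Lemma~\ref{l:scales} with $Z=rU$ therefore gives
$$
(1-d(\lambda))\log\beta\le h(X+rS)-h(X+rU)\le h(X+rU+rS)-h(X+rU),
$$
since an independent summand cannot decrease entropy. The last difference is the
mutual information in the statement.
\end{proof}

\subsection{Overlap entropy}

\begin{definition}
The \emph{overlap entropy} of finite Borel measures $\nu_1,\dots,\nu_m$ on
$\bbR$ with sum $\nu$ is
$$
F(\nu_1,\dots,\nu_m)=-\sum_{i=1}^m\int\log\frac{d\nu_i}{d\nu}\,d\nu_i\ \in\ [0,\nu(\bbR)\log m].
$$
\end{definition}

This is a version for measures of the function $f$ of~\cite[\S1]{FF22}. It is
symmetric, homogeneous of degree one, and unchanged when one affine bijection is
applied to all the measures.

\begin{lemma}\label{l:F}
\begin{enumerate}
\item $F(\nu_1,\nu_2,\nu_3,\dots,\nu_m)=F(\nu_1,\nu_2)+F(\nu_1+\nu_2,\nu_3,\dots,\nu_m)$.
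\item If $\nu_3$ and $\nu_2$ are mutually singular, then
$F(\nu_1+\nu_3,\nu_2)=F(\nu_1,\nu_2)$.
\item For every Borel function $q\colon\bbR\to[0,1]$,
$$
F(\nu_1,\nu_2)\le-\int\log q\,d\nu_1-\int\log(1-q)\,d\nu_2 .
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is the chain rule for Radon--Nikodym derivatives. For (ii), take a
$\nu_3$-null set carrying $\nu_2$. This set contributes equally to the two
sides, and its complement contributes zero to both. For (iii), put
$p=d\nu_1/d\nu$ and integrate the inequality
$-p\log p-(1-p)\log(1-p)\le-p\log q-(1-p)\log(1-q)$ against~$\nu$.
\end{proof}

When $\lambda$ is fixed we write $\mu^s$ for the law of $X+s$. The conditional
entropy of $\eta$ given $X+t\eta$ is $F(\frac12\mu^0,\frac12\mu^t)$, and so
\begin{equation}\label{eq:FPhi}
F(\mu^s,\mu^{s+t})=2\bigl(\log2-\Phi_\lambda(t)\bigr).
\end{equation}

\section{Computing the sharp lower bound}\label{s:compute}

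In this section we deduce Theorem~\ref{t:main} from Theorem~\ref{t:key}, whose
proof is deferred to Section~\ref{s:key}. We work with Bernoulli convolutions.
Thus $X$ takes values in $[0,L]$, where $L=(\beta-1)^{-1}$, and $L-X$ has the
same law as $X$.

In \S\ref{ss:renorm} and \S\ref{ss:test} we assume that
$|\beta-\beta_3|\le10^{-5}$, and we set
$$
t=\beta^3-\beta^2-\beta-1,\qquad\delta=4\cdot10^{-4}.
$$
Note that $t=0$ only for $\beta=\beta_3$. The bounds listed in
Appendix~\ref{ap} and the mean value theorem give $|t|\le5.5\cdot10^{-5}$ and
\begin{equation}\label{eq:small}
(1+\beta^3)|t|<\delta,\qquad 1<L<L+2\delta<\beta<2.
\end{equation}

\subsection{Renormalising the overlap}\label{ss:renorm}

Magnifying by $\beta^3$ reveals two nearly coincident copies of $\mu_\lambda$
inside the overlap of $\mu^0$ and~$\mu^1$.

\begin{lemma}\label{l:renorm}
Put $K=F(\mu^0+\mu^t,\mu^{1+t})$, $a=\beta^3t$ and $b=t+\beta^3t$. Then
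\begin{align}
8F(\mu^0,\mu^1)&=F(\mu^{-1}+\mu^0,\ \mu^t+\mu^{1+t}),\label{eq:ren1}\\
8K&=F(\mu^{-1}+\mu^0+\mu^{a-1}+\mu^a,\ \mu^b+\mu^{1+b}).\label{eq:ren2}
\end{align}
\end{lemma}

\begin{proof}
We have $\beta^3X=(\xi_1\beta^2+\xi_2\beta+\xi_3)+X'$, where $X'$ is a copy of
$X$ independent of $\xi_1,\xi_2,\xi_3$. The bracket is uniformly distributed on
a set $W$ of eight numbers, which is invariant under
$w\mapsto\beta^2+\beta+1-w$. Hence the map $T(x)=\beta^3x-(\beta^2+\beta+1)$
satisfies
$$
T_*\mu^s=\frac18\sum_{w\in W}\mu^{\beta^3s-w},\qquad
T_*\mu^{1+s}=\frac18\sum_{w\in W}\mu^{t+\beta^3s+w}.
$$
Let $s\in\{0,t\}$. By~\eqref{eq:small}, the term with index $w$ is supported in
$(-\infty,L+\delta-w]$ in the first sum and in $[w-\delta,\infty)$ in the
second. Every $w\in W\setminus\{0,1\}$ satisfies $w\ge\beta>L+2\delta$, so a
term with such an index has support disjoint from those of all terms of the
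other kind. Now apply $T$ to the arguments of $F(\mu^0,\mu^1)$ and of $K$, and
discard these terms using Lemma~\ref{l:F}(ii).
\end{proof}

This leads to an exact formula for the dimension.

\begin{proposition}\label{p:identity}
$10\,d(\lambda)\log\beta=9\log2-K+\Phi_\lambda(t)$.
\end{proposition}

\begin{proof}
We evaluate $E=F(\mu^{-1},\mu^0,\mu^t,\mu^{1+t})$ in two ways using
Lemma~\ref{l:F}(i). Merging the first two measures and the last two, and
applying~\eqref{eq:ren1}, we get
$$
E=2F(\mu^0,\mu^1)+F(\mu^{-1}+\mu^0,\mu^t+\mu^{1+t})=10F(\mu^0,\mu^1).
$$
Merging the middle two first, we get
$$
E=F(\mu^0,\mu^t)+F(\mu^{-1},\mu^0+\mu^t)+F(\mu^{-1}+\mu^0+\mu^t,\mu^{1+t}).
$$
The reflection $x\mapsto L+t-x$ sends $\mu^s$ to $\mu^{t-s}$, so the second term
equals $K$. The third term also equals $K$, by Lemma~\ref{l:F}(ii), because
$\mu^{-1}$ and $\mu^{1+t}$ have disjoint supports. Therefore
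$$
10F(\mu^0,\mu^1)=F(\mu^0,\mu^t)+2K.
$$
By~\eqref{eq:FPhi} this reads $10\Phi_\lambda(1)=9\log2-K+\Phi_\lambda(t)$.
Finally, $(\xi_1,\beta X)$ has the same law as $(\eta,X+\eta)$, so
$\Phi_\lambda(1)=d(\lambda)\log\beta$ by~\eqref{eq:FH}.
\end{proof}

\subsection{Choosing the test function}\label{ss:test}

We shall bound $K$ in terms of the two probabilities
$$
m_-=\Prob(X\ge1),\qquad m_+=\Prob(X\ge1-2\delta).
$$

\begin{lemma}\label{l:mass}
We have $m_-\ge\frac9{64}$ and $m_+\le\frac{37}{256}$.
\end{lemma}

\begin{proof}
Let $X_*=\sum\xi_k\tau^k$ be formed from the same digits as $X$, and let
$L_*=(\beta_3-1)^{-1}$. Then
$$
|X-X_*|\le\sum_{k\ge1}|\lambda^k-\tau^k|=|L-L_*|=LL_*|\beta-\beta_3|<2\cdot10^{-5}.
$$
Since $\tau+\tau^2+\tau^3=1$, an initial string $(110)^j$ contributes
$1-\tau^{3j}$ to $X_*$. Every digit sequence falls into one of three cases.

\emph{Case 1: it begins with $(110)^j111$, where $j\in\{0,1,2\}$.} This has
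probability $\frac18+\frac1{64}+\frac1{512}=\frac{73}{512}$. Here
$X_*=1+\sum_{k>3j+3}\xi_k\tau^k$. Unless $\xi_{3j+4},\dots,\xi_{12}$ all vanish,
we have $X_*\ge1+\tau^{12}>1+6\cdot10^{-4}$, and so $X>1$. It follows that
$m_-\ge\frac{73}{512}-3\cdot2^{-12}>\frac9{64}$.

\emph{Case 2: it begins with $(110)^jw$, where $j\in\{0,1,2\}$ and $w$ is a word
of length three other than $110$ and $111$.} The word $w$ contributes at most
$\tau^{3j}(\tau+\tau^3)=\tau^{3j}(1-\tau^2)$, and the later digits contribute at
most $\tau^{3j+3}L_*$. Hence
$$
X_*\le1-\tau^{3j+3}(\beta_3-L_*)\le1-\frac{0.64}{242}<1-2\cdot10^{-3},
$$
and so $X<1-2\delta$.

\emph{Case 3: it begins with $(110)^3$.} This has probability $\frac1{512}$.

Only Cases 1 and 3 contribute to $m_+$, so $m_+\le\frac{74}{512}$.
\end{proof}

\begin{lemma}\label{l:K}
$K<0.2654$.
\end{lemma}

\begin{proof}
The intervals $J_1=[-\delta,L-1+\delta]$ and $J_2=[1-\delta,L+\delta]$ are
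disjoint by~\eqref{eq:small}. We apply Lemma~\ref{l:F}(iii) to the right-hand
side of~\eqref{eq:ren2} with the following step function.
\begin{center}
\begin{tabular}{|c|ccccc|}
\hline
$x$ & left of $J_1$ & in $J_1$ & between $J_1$ and $J_2$ & in $J_2$ & right of $J_2$\\
\hline
$q(x)$ & $1$ & $4/5$ & $2/3$ & $1/2$ & $0$\\
\hline
\end{tabular}
\end{center}
Let $|s|\le\delta$. The measure $\mu^s$ is supported in $[-\delta,L+\delta]$,
the measure $\mu^{s-1}$ has no mass to the right of $J_1$, and $\mu^{s+1}$ has
none to the left of $J_2$. Using the symmetry of $X$ we find
\begin{align*}
\mu^{s-1}(J_1)=\mu^s(J_2)&=\Prob(X\ge1-\delta-s),\\
\mu^s(J_1)=\mu^{s+1}(J_2)&=\Prob(X\ge1-\delta+s),
\end{align*}
and both numbers lie in $[m_-,m_+]$. Consequently
\begin{align*}
-\textstyle\int\log q\,d\mu^{s-1}&\le m_+\log\tfrac54,\\
-\textstyle\int\log q\,d\mu^{s}&\le\log\tfrac32+m_+\log\tfrac43-m_-\log\tfrac65,\\
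-\textstyle\int\log(1-q)\,d\mu^{s}&\le\log3+m_+\log\tfrac53-m_-\log\tfrac32,\\
-\textstyle\int\log(1-q)\,d\mu^{s+1}&\le m_+\log2 .
\end{align*}
By~\eqref{eq:small} we may use the first two lines with $s=0$ and with $s=a$,
and the last two with $s=b$. Adding the six inequalities and applying
Lemma~\ref{l:mass}, we obtain
\begin{align*}
8K&\le\log\tfrac{27}4+m_+\log\tfrac{250}{27}-m_-\log\tfrac{54}{25}\\
&\le1.90955+\tfrac{37}{256}\cdot2.22563-\tfrac9{64}\cdot0.77010<2.123 .\qedhere
\end{align*}
\end{proof}

\subsection{Proof of Theorem~\ref{t:main}}

We start with (iii). Let $0<|\beta-\beta_3|\le10^{-5}$, so that $t\ne0$. By
Proposition~\ref{p:identity}, Lemma~\ref{l:K} and Theorem~\ref{t:key}(i),
\begin{equation}\label{eq:final}
10\,d(\lambda)\ge\frac{6.2383-0.2654}{0.60939}+\frac{\Phi_\lambda(t)}{\log\beta}
>9.8014+0.54\,\bigl(1-d(\lambda)\bigr).
\end{equation}
Thus $10.54\,(1-d(\lambda))<0.1986$, and $1-d(\lambda)<0.0189$ as claimed.

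Part (i) follows from (ii), so it remains to prove (ii). Consider the compact
set
$$
\Lambda=\bigl\{\lambda\in[\tfrac12,\tfrac1{\sqrt2}] : |\lambda^{-1}-\beta_3|\ge10^{-5}\bigr\}.
$$
The measure $\mu_{1/2}$ is Lebesgue measure on $[0,1]$, so
$d(\frac12)=d(\frac1{\sqrt2})=1$ by~\eqref{eq:power}. Together with
Theorem~\ref{t:FF} this shows that $d>d(\tau)$ on $\Lambda$. Being lower
semicontinuous, $d$ attains its minimum on $\Lambda$. By (iii)
and~\eqref{eq:value} there is therefore $\gamma>0$ with
\begin{equation}\label{eq:gap}
d(\lambda)\ge d(\tau)+\gamma\qquad
\text{for all }\lambda\in[\tfrac12,\tfrac1{\sqrt2}]\setminus\{\tau\}.
\end{equation}

Now let $\frac1{\sqrt2}<\lambda<1$ and choose $j\ge1$ with
$\lambda^{2^j}\in[\frac12,\frac1{\sqrt2}]$. If $\lambda^{2^j}\ne\tau$, then
\eqref{eq:power} and~\eqref{eq:gap} give the required bound. Otherwise
$d(\lambda)\ge d(\sqrt\tau)$, and it suffices to know that $d(\sqrt\tau)=1$.
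This is a case of a result of Hare and Sidorov~\cite{HS18}, and we include the
short argument.

Suppose that $\sqrt{\beta_3}\in\bbQ(\beta_3)$. Its minimal polynomial is then
$P(x)=x^3+a_1x^2+a_2x+a_3\in\bbZ[x]$, and $-P(x)P(-x)=x^6-x^4-x^2-1$. Comparing
coefficients gives $a_2^2=2a_1a_3-1$ and $a_1^2=2a_2+1$. So $a_2$ is odd and
$a_1^2\equiv3\pmod4$, which is impossible. Hence $\sqrt\tau\notin\bbQ(\tau)$,
and the value of $\sum_{k=1}^{2n}\xi_k\tau^{k/2}$ determines the sums over even
and over odd $k$ separately. These two sums are independent, so
$g(\sqrt\tau)=g(\tau)$. By~\eqref{eq:hochman},
$d(\sqrt\tau)=\min\{1,2d(\tau)\}=1$. \qed

\begin{remark}
At $\lambda=\tau$ the term $\Phi_\lambda(t)$ vanishes, and the first inequality
in~\eqref{eq:final} gives $d(\tau)>0.98014$. Comparison with~\eqref{eq:value}
shows that our estimates lose less than $0.0003$ there, whereas
Theorem~\ref{t:key} raises the bound by about $0.001$.
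\end{remark}

\section{Asymptotic bounds: proof of Theorem~\ref{t:near1}}

Put $\eps=\log\beta$, which we assume to be small, and $r=\eps^{0.115/\eps}$.
The letter $C$ denotes absolute constants. We show that $\mu_\lambda$ smoothed
at scale $r$ is almost invariant under translations of size $r$, and then apply
Corollary~\ref{c:scales}.

The Fourier transform $\widehat\mu_\lambda(\omega)=\mathbb Ee^{i\omega X}$
satisfies
\begin{equation}\label{eq:fourier}
|\widehat\mu_\lambda(\omega)|=\prod_{k\ge1}|\cos(\omega\lambda^k/2)|.
\end{equation}
Let $n=\lceil1/\eps\rceil$ and $|\omega|\ge2\pi n$. For $0\le j<n$, the number
of $k\ge1$ for which $|\omega|\lambda^k/2$ lies in
$[(j+\frac14)\pi,(j+\frac34)\pi]$ is at least
$$
\frac1\eps\log\frac{4j+3}{4j+1}-1\ge\frac1{\eps(2j+1)}-1 .
$$
Summing over $j$, we find at least $\frac1{2\eps}\log\frac1\eps-n$ factors
in~\eqref{eq:fourier} whose square is at most~$\frac12$. Since
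$\frac12\log2>3\cdot0.115$, for small $\eps$ we get
\begin{equation}\label{eq:decay}
|\widehat\mu_\lambda(\omega)|^2\le2^n\eps^{(\log2)/(2\eps)}\le r^3
\qquad\text{for }|\omega|\ge2\pi n .
\end{equation}

Let $f_s$ be the density of $X+rU+s$, and let $s,s'\in[0,2r]$. The density of
$rU$ has squared $L^2$ norm $1/r$. We apply Plancherel's theorem, splitting the
integral at $|\omega|=2\pi n$ and using~\eqref{eq:decay}:
$$
\|f_s-f_{s'}\|_2^2\le\frac1{2\pi}\int_{-2\pi n}^{2\pi n}(2r\omega)^2\,d\omega+\frac{4r^3}r
\le Cr^2\eps^{-3}.
$$
Both densities are supported in $[0,L+3r]\subset[0,2/\eps]$. By the
Cauchy--Schwarz inequality, $\|f_s-f_{s'}\|_1\le Cr\eps^{-2}$.

The function $f=\frac13(f_0+f_r+f_{2r})$ is the density of $X+3rU$, so
$f_s\le3f$ for $s\in[0,2r]$. As $\log y\le y-1$, we obtain
$$
\int f_s\log\frac{f_s}f\le\int\frac{f_s}f\,(f_s-f)\le3\|f_s-f\|_1\le Cr\eps^{-2}.
$$
Given $S$, the variable $X+rU+rS$ has density $f_{rS}$, and $rS\in[0,2r]$.
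Mutual information is at most the average relative entropy of the conditional
laws with respect to any fixed probability measure. Hence
$I(S;X+rU+rS)\le Cr\eps^{-2}$, and Corollary~\ref{c:scales} gives
$$
1-d(\lambda)\le C\eps^{-3}\eps^{0.115/\eps}.
$$
The theorem follows, since $0.115>\frac19$ and $\eps/(1-\lambda)\to1$ as
$\lambda\to1$. \qed

\section{Translation information and jumps of the dimension}\label{s:key}

\subsection{Proof of Theorem~\ref{t:key}}

Corollary~\ref{c:scales} says that if the dimension drops, then a random real
shift $S$ can be partly detected, at any scale. The idea is that the uniform
noise $U$ hides everything about $S$ except a random rounding of it to an
integer. Integer shifts can in turn be compared with the single shift $\eta$.

The function $\Phi_\lambda$ is even, so we assume that $t>0$. With $U$ and $S$
as in Corollary~\ref{c:scales}, write
$$
U+S=N+V,\qquad N\in\bbZ,\quad V\in[0,1).
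$$
Given $S$, the variable $V$ is uniform on $[0,1)$. Thus $S$, $V$ and $X$ are
independent. Moreover $N=\lceil S-V\rceil$ is a function of $S$ and $V$. By
Corollary~\ref{c:scales} with $r=t$ and data processing,
\begin{equation}\label{eq:round}
\begin{split}
(1-d(\lambda))\log\beta&\le I(S;X+tN+tV)\le I\bigl(S;(X+tN,V)\bigr)\\
&=I(S;X+tN\mid V)=\int_0^1I(N_v;X+tN_v)\,dv,
\end{split}
\end{equation}
where $N_v=\lceil S-v\rceil$. The last equality holds because $X+tN_v$ depends
on $S$ only through $N_v$.

\begin{proof}[Proof of part (i)]
Let $\eta_p$ be independent of $X$, equal to $1$ with probability $p$ and to $0$
otherwise. The function $p\mapsto I(\eta_p;X+t\eta_p)$ is concave. The
reflection $x\mapsto L+t-x$ shows that it is invariant under $p\mapsto1-p$. So
it is largest at $p=\frac12$:
\begin{equation}\label{eq:biased}
I(\eta_p;X+t\eta_p)\le\Phi_\lambda(t)\qquad\text{for }0\le p\le1 .
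\end{equation}

If $\beta-1\le v<1$, then $N_v\in\{0,1\}$, and the integrand
in~\eqref{eq:round} is at most $\Phi_\lambda(t)$.

If $0<v<\beta-1$, then $N_v\in\{0,1,2\}$ and
$$
\mathbb Ez^{N_v}=\lambda\bigl(v+z+(\beta-1-v)z^2\bigr).
$$
Since $4v(\beta-1-v)\le(\beta-1)^2<1$, this polynomial has two negative real
roots. It is therefore a product of two linear probability generating functions.
In other words, $N_v$ has the law of $A+B$, where $A$ and $B$ take values in
$\{0,1\}$ and $A,B,X$ are independent. The chain rule, data processing
and~\eqref{eq:biased} give
\begin{align*}
I(N_v;X+tN_v)&=I(A;X+tA+tB)+I(B;X+tA+tB\mid A)\\
&\le I(A;X+tA)+I(B;X+tB)\le2\Phi_\lambda(t).
\end{align*}

Altogether the integral in~\eqref{eq:round} is at most
$\bigl((2-\beta)+2(\beta-1)\bigr)\Phi_\lambda(t)=\beta\,\Phi_\lambda(t)$.
\end{proof}

\begin{proof}[Proof of part (ii)]
Now $N_v\in\{0,\dots,M\}$. Let $\Delta=\sup_E|\mu^0(E)-\mu^t(E)|$, the supremum
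being over Borel sets. Each of $\mu^0$ and $\mu^t$ is at total variation
distance $\Delta/2$ from their average, so Pinsker's inequality gives
$\Phi_\lambda(t)\ge\Delta^2/2$.

Let $\varphi_j$ be the density of $\mu^{jt}$ with respect to
$\sum_{i=0}^M\mu^{it}$. Since
$\varphi_0-\min_j\varphi_j\le\sum_{j<M}(\varphi_j-\varphi_{j+1})_+$, the largest
measure $\sigma$ lying below all of $\mu^0,\mu^t,\dots,\mu^{Mt}$ has mass
$1-\kappa$ with $\kappa\le M\Delta$. Given $N_v=j$, we can generate a sample
from $\mu^{jt}$ by tossing a coin independent of $N_v$: with probability
$1-\kappa$ we sample from the normalisation of $\sigma$, and otherwise from the
normalisation of $\mu^{jt}-\sigma$. In the first case the sample is independent
of $N_v$. Revealing the coin can only increase the mutual information, so
$$
I(N_v;X+tN_v)\le\kappa H(N_v)\le M\log(M+1)\sqrt{2\Phi_\lambda(t)} .
$$
Substituting this in~\eqref{eq:round} completes the proof.
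\end{proof}

\subsection{Proof of Theorem~\ref{t:jump}}

Let $u\ne v$ be words which overlap exactly at $\lambda_0$. Replacing them by
the concatenations $uv$ and $vu$, we may assume that they have the same
probability $p>0$. Let $n$ be their length and put
$$
t(\lambda)=\sum_{k=1}^n(u_k-v_k)\lambda^{k-n}.
$$
This is a nonzero Laurent polynomial vanishing at $\lambda_0$. Hence
$t(\lambda)\ne0$ in a punctured neighbourhood of $\lambda_0$.

Let $w=(\xi_1,\dots,\xi_n)$, and let $\bar w$ be obtained from $w$ by
identifying the two values $u$ and $v$. We write $X_\lambda$ for $X$. The chain
rule and~\eqref{eq:FH} give $I(w;X_\lambda)=n\,d(\lambda)\log\beta$. Conditional
on $w\in\{u,v\}$, the two words are equally likely and $X_\lambda$ is an affine
image of $X'+t(\lambda)\eta$, where $\eta$ indicates that $w=u$ and $X'$ is an
independent copy of $X_\lambda$. Every other value of $\bar w$ determines $w$.
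Therefore
\begin{equation}\label{eq:split}
n\,d(\lambda)\log\beta=I(\bar w;X_\lambda)+I(w;X_\lambda\mid\bar w)
=I(\bar w;X_\lambda)+2p\,\Phi_\lambda(t(\lambda)).
\end{equation}
In particular, $I(\bar w;X_{\lambda_0})=n\,d(\lambda_0)\log\lambda_0^{-1}$.

Let $\alpha$ be the lower limit in the theorem, and choose
$\lambda_j\to\lambda_0$ with $\lambda_j\ne\lambda_0$ and
$d(\lambda_j)\to\alpha$. We pass to the limit in~\eqref{eq:split}, using lower
semicontinuity for the first term on the right and Theorem~\ref{t:key}(ii), with
a fixed $M>\lambda_0^{-1}$, for the second. This gives
$$
\alpha\ge d(\lambda_0)+c\,(1-\alpha)^2,\qquad
c=\frac{p\log\lambda_0^{-1}}{nM^2\log^2(M+1)}>0 .
$$
If $\alpha<1$, it follows that $\alpha>d(\lambda_0)$. If $\alpha=1$, the same
holds by hypothesis.

Finally, consider Bernoulli convolutions with $\lambda_0\in(\frac12,1)$ and
$d(\lambda_0)<1$. By Varj\'u's theorem $\lambda_0$ is algebraic,
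and~\eqref{eq:hochman} gives $g(\lambda_0)<\log\lambda_0^{-1}<\log2$. So there
is an exact overlap at $\lambda_0$, and the first part applies. \qed

\section{Pisot parameters: proof of Theorem~\ref{t:pisot}}

We return to Bernoulli convolutions. Erd\H os~\cite{E39} showed that the Fourier
transform does not tend to zero at a Pisot parameter. We make his estimate
uniform along a sequence of parameters and convert it into a bound on the
dimension.

\subsection{From Fourier coefficients to dimension}

An estimate of the following kind is proved with Riesz products
in~\cite[\S2]{CFMZ}. Here it comes quickly from Lemma~\ref{l:scales}.

\begin{lemma}\label{l:fourier}
Let $1<\beta<2$, and suppose that
$\prod_{k\in\bbZ}|\cos(\pi\omega\beta^k)|\ge c_0>0$ for some real
$\omega\ne0$. Then $d(\lambda)\le1-4e^{-4}c_0^2$.
\end{lemma}

\begin{proof}
Let $G$ be an independent standard Gaussian, let $s>0$, and let $f$ be the
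density of $X+sG$. Choose $m\in\bbZ$ so that $\zeta=2\pi|\omega|\beta^m$
satisfies $1\le s\zeta\le2$. By~\eqref{eq:fourier},
$|\widehat\mu_\lambda(\zeta)|\ge c_0$. De Bruijn's
identity~\cite[\S17.7]{CT06} and the Cauchy--Schwarz inequality give
$$
s\frac{d}{ds}h(X+sG)=s^2\int\frac{(f')^2}f\ge s^2\Bigl|\int f'(x)e^{i\zeta x}dx\Bigr|^2
=(s\zeta)^2e^{-(s\zeta)^2}|\widehat\mu_\lambda(\zeta)|^2\ge4e^{-4}c_0^2 .
$$
Integrating from $s$ to $\beta s$ and applying Lemma~\ref{l:scales}, we get
$I(\xi_1;X+sG)\le(1-4e^{-4}c_0^2)\log\beta$. Now let $s\to0$, and use lower
semicontinuity and~\eqref{eq:FH}.
\end{proof}

\subsection{Constructing the parameters and the frequencies}

We use two of the classical families of Pisot numbers, see~\cite{A66}. Define
polynomials $P,A,B$ as follows.
\begin{center}
\begin{tabular}{|c|ccc|}
\hline
$\theta$ & $P$ & $A$ & $B$\\
\hline
$\beta_2$ & $x^2-x-1$ & $1$ & $x^2-1$\\
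$\beta_3$ & $x^3-x^2-x-1$ & $x+1$ & $x^3-1$\\
\hline
\end{tabular}
\end{center}
At $x=e^{i\phi}$ the value of $|P|^2$ is $3-2\cos2\phi$ in the first case and
$4+2\cos\phi-2\cos3\phi$ in the second. In both cases
\begin{equation}\label{eq:pyth}
|P|^2=|A|^2+|B|^2\qquad\text{on the unit circle.}
\end{equation}

Put $Q_n=x^nP-A$. Applying Rouch\'e's theorem to $x^nP-sA$ and letting
$s\uparrow1$, we see that $Q_n$ has at most one root outside the closed unit
disc, counted with multiplicity. We have $Q_n(\theta)<0$, and $Q_n(x)\to\infty$
as $n\to\infty$ for each $x>\theta$. So there is such a root $\theta_n>\theta$,
and $\theta_n\to\theta$. By~\eqref{eq:pyth}, any root of $Q_n$ on the unit
circle is a root of $B$, hence a root of unity and not a conjugate of
$\theta_n$. Thus $\theta_n$ is a Pisot number.

By Lemma~\ref{l:fourier}, Theorem~\ref{t:pisot} is a consequence of the
following proposition.

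\begin{proposition}
Let $\omega_n=B(\theta_n)^3/Q_n'(\theta_n)\ne0$. There is $c_0>0$ such that
$\prod_{k\in\bbZ}|\cos(\pi\omega_n\theta_n^k)|\ge c_0$ for all large $n$.
\end{proposition}

\begin{proof}
For a rational function $R$ with no poles on the unit circle, put
$$
w_k(R)=\frac1{2\pi i}\oint_{|x|=1}x^kR(x)\,dx,\qquad k\in\bbZ .
$$
By Parseval's identity, $\|w(R)\|_{\ell^2}\le\max_{|x|=1}|R|$. If $R$ is a
quotient of integer polynomials with monic denominator, then its Laurent series
at infinity has integer coefficients. Moving the contour to a large circle then
gives
\begin{equation}\label{eq:res}
w_k(R)+\sum_{|z|>1}\operatorname{Res}_{x=z}x^kR(x)\in\bbZ .
\end{equation}

Consider $R_n=B^3/Q_n$ and $\rho_j=B^3A^j/P^{j+1}$ for $j\ge0$. On the unit
circle write $y=|B/P|^2\in[0,1]$. By~\eqref{eq:pyth},
$|\rho_j|=|P|^2y^{3/2}(1-y)^{j/2}=O(j^{-3/2})$ uniformly, and so
$$
\Sigma:=\sum_{j\ge0}\|w(\rho_j)\|_{\ell^2}<\infty .
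$$
On the circle, away from the zeros of $B$, summing a geometric series gives
$R_n=\sum_{j\ge0}x^{-n(j+1)}\rho_j$. The series converges uniformly. Hence $R_n$
has no poles on the circle, and
\begin{equation}\label{eq:sum}
w_k(R_n)=\sum_{j\ge0}w_{k-n(j+1)}(\rho_j),\qquad\|w(R_n)\|_{\ell^2}\le\Sigma .
\end{equation}
By~\eqref{eq:res}, $\omega_n\theta_n^k\equiv-w_k(R_n)\pmod1$. We need to keep
these real numbers away from $\frac12+\bbZ$.

We claim first that no $w_k(\rho_j)$ lies in $\frac12+\bbZ$. By~\eqref{eq:res}
it is enough to check this for
$z=\operatorname{Res}_{x=\theta}x^k\rho_j(x)\in\bbQ(\theta)$.
\begin{itemize}
\item If $\theta=\beta_2$, then $z$ is a Taylor coefficient at $\theta$ of
$x^kB(x)^3(x-\theta+\sqrt5)^{-j-1}$. As $\theta$ is a unit, $5^mz$ is an
algebraic integer for some $m$.
\item If $\theta=\beta_3$, then the trace of $z$ is the sum of the residues of
$x^k\rho_j$ at the three roots of $P$. It is an integer, because the residues at
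$\infty$ and at $0$ are integers ($P$ is monic and $P(0)=-1$). So if $z$ is
rational, then $3z\in\bbZ$.
\end{itemize}
In neither case can $z$ lie in $\frac12+\bbZ$, which proves the claim. Since
$\Sigma<\infty$, only finitely many pairs $(j,k)$ have $|w_k(\rho_j)|>\frac14$.
Hence there is $\kappa>0$ such that every $w_k(\rho_j)$ is at distance at least
$3\kappa$ from $\frac12+\bbZ$.

Choose $J$ with $\sum_{j>J}\|w(\rho_j)\|_{\ell^2}<\kappa$, and take $n$ so large
that $\sum_{j\le J}\sup_{|i|\ge n/2}|w_i(\rho_j)|<\kappa$. For each $k$, at most
one $j$ satisfies $|k-n(j+1)|<n/2$. So the sum in~\eqref{eq:sum} is within
$2\kappa$ of one of its terms, and $w_k(R_n)$ is at distance at least $\kappa$
from $\frac12+\bbZ$. There is a constant $C_\kappa$ such that
$|\cos\pi y|\ge\exp(-C_\kappa y^2)$ for all real $y$ at distance at least
$\kappa$ from $\frac12+\bbZ$. We conclude that
$$
\prod_{k\in\bbZ}|\cos(\pi\omega_n\theta_n^k)|=\prod_{k\in\bbZ}|\cos\pi w_k(R_n)|
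\ge\exp(-C_\kappa\Sigma^2),
$$
and the right-hand side does not depend on $n$.
\end{proof}

\appendix
\section{Numerical data}\label{ap}

If $|\beta-\beta_3|\le10^{-5}$, then $1.83927<\beta<1.83930$. The table lists
the bounds used in Section~\ref{s:compute}. Each quantity on the left is
monotone in $\beta$ on this interval, so it suffices to check the endpoints.

\begin{center}
\begin{tabular}{|l|l||l|l|}
\hline
quantity & bound & quantity & bound\\
\hline
$\lambda$ & $>0.54$ & $9\log2$ & $>6.2383$\\
$L=(\beta-1)^{-1}$ & $\in(1.191,\,1.192)$ & $\log(27/4)$ & $<1.90955$\\
$3\beta^2-2\beta-1$ & $\in(5.4,\,5.5)$ & $\log(250/27)$ & $<2.22563$\\
$\beta^3$ & $<6.23$ & $\log(54/25)$ & $>0.77010$\\
$\log\beta$ & $<0.60939$ & $6.23^3$ & $<242$\\
$\beta-L$ & $>0.64$ & $6.23^4$ & $<1510$\\
\hline
\end{tabular}
\end{center}

\begin{thebibliography}{99}
\small

\bibitem{AZ91} J. C. Alexander and D. Zagier. The entropy of a certain
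infinitely convolved Bernoulli measure. \emph{J. London Math. Soc.} (2) 44
(1991), 121--134.

\bibitem{A66} M. Amara. Ensembles ferm\'es de nombres alg\'ebriques.
\emph{Ann. Sci. \'Ecole Norm. Sup.} (3) 83 (1966), 215--270.

\bibitem{BK21} A. Batsis and T. Kempton. Measures on the spectra of algebraic
integers. arXiv:2102.07581.

\bibitem{BV19} E. Breuillard and P. P. Varj\'u. On the dimension of Bernoulli
convolutions. \emph{Ann. Probab.} 47 (2019), 2582--2617.

\bibitem{BV20} E. Breuillard and P. P. Varj\'u. Entropy of Bernoulli
convolutions and uniform exponential growth of linear groups.
\emph{J. Anal. Math.} 140 (2020), 443--481.

\bibitem{CFMZ} G. Cheng, X. Fang, X. Ma and H. Zhang. Strict Hausdorff-dimension
drop for quartic Salem Bernoulli convolutions. arXiv:2610.12072.

\bibitem{CT06} T. M. Cover and J. A. Thomas. \emph{Elements of Information
Theory}, 2nd edition. Wiley, 2006.

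\bibitem{E39} P. Erd\H os. On a family of symmetric Bernoulli convolutions.
\emph{Amer. J. Math.} 61 (1939), 974--976.

\bibitem{F05} D.-J. Feng. The limited Rademacher functions and Bernoulli
convolutions associated with Pisot numbers. \emph{Adv. Math.} 195 (2005),
24--101.

\bibitem{FF22} D.-J. Feng and Z. Feng. Estimates on the dimension of
self-similar measures with overlaps. \emph{J. London Math. Soc.} (2) 105 (2022),
2104--2135. arXiv:2103.01700.

\bibitem{FH09} D.-J. Feng and H. Hu. Dimension theory of iterated function
systems. \emph{Comm. Pure Appl. Math.} 62 (2009), 1435--1500.

\bibitem{G63} A. M. Garsia. Entropy and singularity of infinite convolutions.
\emph{Pacific J. Math.} 13 (1963), 1159--1169.

\bibitem{GKT02} P. J. Grabner, P. Kirschenhofer and R. F. Tichy. Combinatorial
and arithmetical properties of linear numeration systems.
\emph{Combinatorica} 22 (2002), 245--267.

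\bibitem{HS18} K. G. Hare and N. Sidorov. A lower bound for the dimension of
Bernoulli convolutions. \emph{Exp. Math.} 27 (2018), 414--418.

\bibitem{H14} M. Hochman. On self-similar sets with overlaps and inverse
theorems for entropy. \emph{Ann. of Math.} 180 (2014), 773--822.

\bibitem{HoS12} M. Hochman and P. Shmerkin. Local entropy averages and
projections of fractal measures. \emph{Ann. of Math.} 175 (2012), 1001--1059.

\bibitem{KK26} S. Kittle and C. Kogler. The exact overlaps conjecture for
self-similar measures on the real line. arXiv:2610.10511.

\bibitem{KPV} V. Kleptsyn, M. Pollicott and P. Vytnova. Uniform lower bounds on
the dimension of Bernoulli convolutions. \emph{Adv. Math.} 395 (2022), 108090.
arXiv:2102.07714.

\bibitem{OA26} OpenAI. The entropy-rate dimension formula for self-similar
measures on the line. Preprint, 2026, \texttt{github.com/openai/math}.

\bibitem{PW25} Y. Polyanskiy and Y. Wu. \emph{Information Theory: From Coding to
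Learning}. Cambridge University Press, 2025.

\bibitem{So95} B. Solomyak. On the random series $\sum\pm\lambda^n$ (an Erd\H os
problem). \emph{Ann. of Math.} 142 (1995), 611--625.

\bibitem{V19} P. P. Varj\'u. On the dimension of Bernoulli convolutions for all
transcendental parameters. \emph{Ann. of Math.} 189 (2019), 1001--1011.

\end{thebibliography}

\end{document}
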